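\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmIntro}{Theorem}
\newtheorem{conjIntro}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\pfr}{\mathfrak p}
\newcommand{\mfr}{\mathfrak m}
\newcommand{\nfr}{\mathfrak n}
\DeclareMathOperator{\ord}{ord}

\title[The Hartshorne--Lichtenbaum problem]{A Halphen bound in higher dimension\\ and the Hartshorne--Lichtenbaum problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

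\begin{document}

\begin{abstract}
Smooth $n$-dimensional subvarieties of $\PP^{2n}$ that are not of general type are conjectured to have bounded degree. We prove, for all $n$ and in all characteristics, that they lie on hypersurfaces of bounded degree, and that the conjecture holds for those contained in an $(n+1)$-fold of bounded degree. This settles the conjecture in codimension two over every algebraically closed field, extending results of Ellingsrud--Peskine and Braun--Ottaviani--Schneider--Schreyer. It also bounds the degree of all smooth $n$-folds in $\PP^{2n}$ having a surface section that is not of general type. The main tool is an analogue of Halphen's genus bound for all Chern classes of the normal bundle.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the canonical class of smooth projective varieties of small codimension. Every smooth projective $n$-fold embeds in $\PP^{2n+1}$, whereas an embedding in $\PP^{2n}$ is a strong constraint. Hartshorne and Lichtenbaum conjectured that smooth rational surfaces in $\PP^4$ have bounded degree. Ellingsrud--Peskine \cite{EP} proved this over $\CC$, for all surfaces that are not of general type.

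Let $k$ be an algebraically closed field. Let $X\subset\PP^N_k$ be a smooth variety of dimension $n$, codimension $c=N-n\ge1$ and degree $d$. Write $H$ for the hyperplane class and $\Ncal$ for the normal bundle. We say that $X$ is of general type if $K_X$ is big. The following generalization is usually attributed to Schneider (for $k=\CC$).

\begin{conjIntro}\label{conj}
If $N\le 2n$ and $X$ is not of general type, then $d$ is bounded in terms of $N$.
\end{conjIntro}

Over $\CC$, the conjecture is known for surfaces in $\PP^4$ by \cite{EP}, for threefolds in $\PP^5$ by Braun--Ottaviani--Schneider--Schreyer \cite{BOSS}, and for $N\le 2n-2$ by Schneider \cite{Sch}. Ciliberto--Di~Gennaro \cite{CDG} extended such results to other ambient varieties. The remaining cases are $N\in\{2n-1,2n\}$ with $c\ge3$. There, the results we know of concern varieties with a prescribed structure. Ionescu--Toma \cite{IT} treat certain scrolls and fibrations. Sabatino \cite{Sab} bounds the degree of threefolds in $\PP^6$ with a ruled hyperplane section, provided that they lie on no fourfold of degree at most $15$ or satisfy further hypotheses.

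The argument of \cite{EP} has two halves: a surface that is not of general type lies on a hypersurface of bounded degree, and such surfaces on a hypersurface of given degree are bounded. Our main result is the first half, in the full range of Conjecture~\ref{conj}. Let $s(X)$ be the least degree of a hypersurface containing $X$. In all statements below, the constants do not depend on $k$.

\begin{thmIntro}[Theorem~\ref{thm-main}]\label{intro-main}
There are constants $s_0,\varepsilon>0$, depending only on $N$, such that if $N\le2n$ and $s(X)>s_0$, then $K_X-\varepsilon s(X)H$ is big. In particular, if $N\le 2n$ and $X$ is not of general type, then $X$ lies on a hypersurface of degree at most $s_0$.
\end{thmIntro}

The second half generalizes as follows. No assumption is made on the singularities of the variety $Y$.

\begin{thmIntro}[Theorem~\ref{thm-divisor}]\label{intro-divisor}
Assume that $N\le2n$ and that $X$ is contained in a variety $Y\subset\PP^N$ of dimension $n+1$ and degree $e$. If $X$ is not of general type, then $d$ is bounded in terms of $N$ and $e$.
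\end{thmIntro}

We obtain two unconditional boundedness statements.

\begin{thmIntro}[Corollaries~\ref{cor-codim2} and~\ref{cor-sections}]\label{intro-bounded}
Assume that $N\le2n$ and $n\ge2$. Then $d$ is bounded in terms of $N$ in each of the following cases:
\begin{enumerate}
\item $c=2$ and $X$ is not of general type;
\item some smooth surface cut on $X$ by a linear subspace of codimension $n-2$ is not of general type.
\end{enumerate}
\end{thmIntro}

Part (1) contains the Hartshorne--Lichtenbaum conjecture in positive characteristic, for which we know no earlier reference. Its proof does not use the classification of surfaces. Part (2) removes the extra hypotheses from the theorem of \cite{Sab} and extends it to all dimensions. We do not prove Conjecture~\ref{conj} in full. What is left open is the case where $N\in\{2n-1,2n\}$, $c\geq3$, and $X$ lies on a hypersurface of bounded degree but on no $(n+1)$-fold of bounded degree.

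Here is the idea of the proof of Theorem~\ref{intro-main}. We attach to $X$ partial degrees $s(X)=\delta_1\le\dots\le\delta_c$, the least degrees of equations defining $X$ at its generic point (Definition~\ref{def-delta}). Their product is comparable to $d$. Estimates of this kind are due to Chardin--Philippon \cite{CP} and Walsh \cite{Wal}. We need a version with transversal equations that is uniform in the characteristic, and we prove it by extracting Frobenius roots. It leads to the next result.

\begin{thmIntro}[Theorems~\ref{thm-halphen} and~\ref{thm-twosided}]\label{intro-halphen}
There is a constant $C$, depending only on $N$, such that for $0\le j\le\min(c,n)$,
\[
c_j(\Ncal)\cdot H^{n-j}\le \frac{C\,d^2}{\delta_1\cdots\delta_{c-j}}.
\]
If $N\le2n$, the opposite inequality holds with $C^{-1}$ in place of $C$.
\end{thmIntro}

For a curve in $\PP^3$ and $j=1$, this is Halphen's bound $g=O(d^2/s(X))$. Now suppose that $N=2n$. The self-intersection formula gives $c_n(\Ncal)=d^2$, while Theorem~\ref{intro-halphen} gives $c_{n-1}(\Ncal)H=O(d^2/s(X))$. We realize the Chern classes of $\Ncal(-1)$ as the powers of a nef divisor $M\le K_X+(n+1)H$ on a modification of $X$. Siu's criterion then shows that $M-tH$ is big for $t$ of the order of $s(X)$.

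The paper is laid out as follows. Section~\ref{sec-prelim} collects facts on positivity and Hilbert functions. Section~\ref{sec-degrees} studies the partial degrees, and Section~\ref{sec-chern} proves Theorem~\ref{intro-halphen}. Theorem~\ref{intro-main} is proved in Section~\ref{sec-main}, and Theorems~\ref{intro-divisor} and~\ref{intro-bounded} in Section~\ref{sec-divisor}. The examples of Section~\ref{sec-examples} show that the hypothesis $N\le2n$ is optimal.

\section{Preliminaries and background}\label{sec-prelim}

\subsection{Notation}\label{subsec-notation}
Varieties are integral. We write $u\ll v$ if $u\le Cv$ for a constant $C>0$ depending only on $N$, and $u=O(v)$ if $|u|\ll v$. For divisor classes, $D\le D'$ means that $D'-D$ is pseudo-effective. Pullbacks by birational morphisms are often omitted.

For a smooth variety $X\subset\PP^N$ as in the introduction, we use the following notation:
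\begin{itemize}
\item $E=\Ncal(-1)$. It is a quotient of $T_{\PP^N}(-1)|_X$, hence globally generated.
\item $A=c_1(E)=K_X+(n+1)H$. It is nef.
\item $a_j=A^jH^{n-j}$ and $m_j=c_j(E)H^{n-j}\ge0$. Thus $a_0=m_0=d$ and $a_1=m_1$.
\item $\lambda=a_1/d$.
\end{itemize}
If $c\le n$, the self-intersection formula \cite[Corollary~6.3]{Ful} gives
\begin{equation}\label{eq-self}
dH^c=c_c(\Ncal)=\sum_{j=0}^c c_j(E)H^{c-j},\qquad\text{hence}\qquad d^2=\sum_{j=0}^c m_j.
\end{equation}

\subsection{Positivity}
The following facts hold on any projective variety of dimension $n$, in any characteristic.

\emph{Siu's criterion} \cite[Theorem~2.2.15]{Laz}. If $D,D'$ are nef $\QQ$-divisors and $D^n>nD^{n-1}D'$, then $D-D'$ is big. Applying this to $tH-A$ with $t>n\lambda$, we get
\begin{equation}\label{eq-Alambda}
A\le n\lambda H.
\end{equation}

\emph{Hodge index inequality} \cite[Section~1.6]{Laz}. If $\Omega$ is a product of $n-2$ nef classes and $D,D'$ are nef, then $(\Omega D^2)(\Omega D'^2)\le(\Omega DD')^2$.

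\emph{Monotonicity.} Let $F$ be a globally generated bundle, and let $D_l\le D'_l$ be nef classes. Then
\[
0\le c_i(F)D_1\cdots D_{n-i}\le c_i(F)D'_1\cdots D'_{n-i}.
\]
To see this, change one factor at a time. The product of a pseudo-effective class with nef classes is a limit of effective cycles, and $c_i(F)$ is nonnegative on these \cite[Example~12.1.7]{Ful}.

\begin{lemma}\label{lem-M}
There exist a birational morphism $\pi\colon Z\to X$ from a projective variety and a nef divisor $M$ on $Z$ such that $M\le A$ and $\pi_*(M^j)=c_j(E)$ for $0\le j\le c$.
\end{lemma}

\begin{proof}
Choose general sections $s_0,\dots,s_c$ of $E$. By a dimension count, the locus where they span a space of dimension at most $c-r$ has codimension at least $r(r+1)$. Let $Z\subset X\times\PP^c$ be the zero scheme of the section $\sum z_is_i$ of $E\boxtimes\Ocal(1)$, and let $M$ be the hyperplane class of $\PP^c$.

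Each component of $Z$ has dimension at least $n$. The part of $Z$ over the locus of rank $c-r$ has dimension at most $n-r^2$, and $Z\to X$ is an isomorphism over the locus of rank $c$. Hence $Z$ is an irreducible, generically reduced local complete intersection. So it is a variety birational to $X$, of class $\sum_i c_i(E)M^{c-i}$. This gives the formula for $\pi_*(M^j)$.

By Cramer's rule, the vector of signed maximal minors of $(s_0,\dots,s_c)$ is proportional to $(z_0,\dots,z_c)$ on $Z$. It therefore defines a nonzero section of $\Ocal_Z(A-M)$.
\end{proof}

We deduce that, for indices between $0$ and $\min(c,n)$,
\begin{equation}\label{eq-logconcave}
m_j\le a_j,\qquad m_j\le n\lambda\, m_{j-1},\qquad m_{j-1}m_{j+1}\le m_j^2 .
\end{equation}

\subsection{Hilbert functions}
Let $h_Y$ denote the Hilbert function of a reduced subscheme $Y\subset\PP^N$. If $Y$ is a variety and $Y'$ is its reduced intersection with a hyperplane not containing it, then
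\begin{equation}\label{eq-difference}
h_Y(t)-h_Y(t-1)\ge h_{Y'}(t).
\end{equation}
The two bounds below are due to Chardin \cite{Cha} and Chardin--Philippon \cite{CP}. We include the short proofs.

\begin{lemma}\label{lem-hilbert}
Let $Y\subset\PP^N$ be a variety of degree $e$ and dimension $m=N-j$.
\begin{enumerate}
\item For $t\ge0$, one has $h_Y(t)\le e\binom{t+m}{m}$.
\item Let $f_1,\dots,f_j$ be forms vanishing on $Y$ whose differentials are independent at a general point of $Y$. Put $\sigma=\sum(\deg f_i-1)$. For $t\ge\sigma$, one has $h_Y(t)\ge e\binom{t-\sigma+m}{m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A general hyperplane section $Y'$ is a variety if $m\ge2$, and consists of $e$ reduced points if $m=1$. Since $h^0(\Ocal_Y(t))\le\sum_{i=0}^t h^0(\Ocal_{Y'}(i))$, part (1) follows by induction.

For (2), cut $Y$ by a general linear subspace of dimension $j$. In affine coordinates $z_1,\dots,z_j$ on this subspace, we obtain a set $\Gamma$ of $e$ common zeros of the $f_i$, at which the Jacobian determinant is nonzero. For $P\in\Gamma$, write $f_i=\sum_l b_{il}\,(z_l-z_l(P))$ with $\deg b_{il}<\deg f_i$. Then $\det(b_{il})$ has degree at most $\sigma$, is nonzero at $P$, and vanishes at the other points of $\Gamma$. Thus $h_\Gamma(t)=e$ for $t\ge\sigma$. Now apply \eqref{eq-difference} $m$ times.
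\end{proof}

\section{The partial degrees}\label{sec-degrees}

\subsection{Definition}
In this section, $X\subset\PP^N$ is any variety of codimension $c\geq 1$ and degree $d$, possibly singular. Choose an affine chart meeting $X$, and identify forms of degree $t$ with polynomials of degree at most $t$ in $R=k[x_1,\dots,x_N]$. Let $\pfr\subset R$ be the ideal of $X$. Let $\mfr$ be the maximal ideal of the regular local ring $R_\pfr$, and $\kappa$ its residue field.

\begin{definition}\label{def-delta}
For $1\le i\le c$, the \emph{partial degree} $\delta_i=\delta_i(X)$ is the least $t$ such that the elements of $\pfr$ of degree at most $t$ span a $\kappa$-subspace of dimension at least $i$ in $\mfr/\mfr^2$. We put $\delta_0=1$.
\end{definition}

Fix $f_1,\dots,f_c\in\pfr$ of degrees $\delta_1,\dots,\delta_c$ that generate $\mfr$. Since $k$ is perfect, their differentials are independent at the generic point of $X$. For $0\le j\le c$, let $Y_j\subset\PP^N$ be the variety defined by the prime ideal $\pfr_j=(f_1,\dots,f_j)R_\pfr\cap R$. Thus
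\[
\PP^N=Y_0\supset Y_1\supset\dots\supset Y_c=X,
\]
and $\deg Y_j\le\delta_1\cdots\delta_j$ by B\'ezout's theorem.

One has $\delta_1=s(X)$. Indeed, a nonzero element of $\pfr$ of least degree is irreducible. So it has a nonzero partial derivative, which cannot lie in $\pfr$.

\subsection{Frobenius roots}
The next proposition turns an equation vanishing to an arbitrary order along $X$ into a transversal one. Its first two steps use Frobenius roots, as in \cite{BMS}, together with the factor $f^{q-1}$ of Fedder's criterion \cite{Fed}.

\begin{proposition}\label{prop-root}
Assume that $k$ has characteristic $p>0$. There is a constant $C_1\geq1$, depending only on $N$, with the following property. If $0\le j<c$ and $\pfr\setminus\pfr_j$ contains a polynomial of degree at most $t$, then $\delta_{j+1}\le C_1(t+\delta_j)$.
\end{proposition}

\begin{proof}
Let $B=R_\pfr/(f_1,\dots,f_j)$. It is a regular local ring, whose maximal ideal $\nfr$ is generated by the images $y_1,\dots,y_{c-j}$ of $f_{j+1},\dots,f_c$. For $u\in R$, write $\bar u$ for its image in $B$ and $\ord u$ for the $\nfr$-adic order of $\bar u$. We are given $g\in R$ with $\deg g\le t$ and $1\le\ord g<\infty$. It suffices to find a polynomial of order $1$ and degree $\ll t+\delta_j$.

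Put $f=f_1\cdots f_j$. For $u\in R$ and a power $q$ of $p$, there is a unique expression
\[
f^{q-1}u=\sum_{\alpha\in\{0,\dots,q-1\}^N}x^\alpha u_\alpha^q,\qquad u_\alpha\in R,
\]
and $\deg u_\alpha\le c\delta_j+(\deg u)/q$. We claim that for $r\ge1$,
\begin{equation}\label{eq-root}
\ord u_\alpha\ge r\ \text{ for all }\alpha\quad\Longleftrightarrow\quad\bar u\in(\nfr^r)^{[q]},
\end{equation}
where $J^{[q]}$ denotes the ideal generated by the $q$th powers of the elements of $J$. Indeed, let $J=(f_1,\dots,f_j)+\mfr^r$. The $x^\alpha$ form a basis of $R_\pfr$ over its subring of $q$th powers, so the left-hand side means that $f^{q-1}u\in J^{[q]}$. In the completion $\kappa[[f_1,\dots,f_c]]$, the ideal $J^{[q]}$ is monomial, and \eqref{eq-root} follows.

\emph{Step 1.} Let $m=\ord g$, choose $q\ge m$, and take $u=g^{\lceil cq/m\rceil}$. Then $cq\le\ord u<(c+1)q$. Thus $\bar u$ lies in $\nfr^{[q]}$ but not in $(\nfr^{c+1})^{[q]}$. By \eqref{eq-root}, some $u_\alpha$ has order between $1$ and $c$. Its degree is at most $c\delta_j+ct$. Replace $g$ by this polynomial.

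\emph{Step 2.} If $\bar g\in\nfr^{[p]}$, apply \eqref{eq-root} with $u=g$ and $q=p$, for $r=1$ and for $r=\ord g$. We find a polynomial of positive order less than $\ord g$, and of degree at most $\deg g+c\delta_j$. After at most $c$ such replacements, we have $1\le\ord g\le c$ and $\bar g\notin\nfr^{[p]}$.

\emph{Step 3.} Let $\mu\ge1$ be the order of the image of $g$ in the local ring $B/\nfr^{[p]}$. The associated graded ring of $B/\nfr^{[p]}$ is
\[
T=\kappa[y_1,\dots,y_{c-j}]/(y_1^p,\dots,y_{c-j}^p).
\]
If $p>c$, then $\mu=\ord g\le c$. Otherwise $\mu\le c(p-1)$. In both cases, $\mu\le c^2$.

For each set $I$ of $j+1$ variables, consider the derivation
\[
D_I(u)=\det\frac{\partial(f_1,\dots,f_j,u)}{\partial x_I}
\]
of $R$. It raises degrees by at most $c\delta_j$. It kills $f_1,\dots,f_j$ and all $p$th powers, so it acts on $B/\nfr^{[p]}$ and induces a $\kappa$-linear derivation of degree $-1$ of $T$. Since $df_1,\dots,df_c$ are independent over $\kappa$, no nonzero linear form in the $y_i$ is killed by all these derivations. Hence their $\kappa$-span contains every $\partial/\partial y_i$.

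A nonzero homogeneous element of $T$ of positive degree has a nonzero partial derivative. So some $D_I(g)$ has order exactly $\mu-1$ in $B/\nfr^{[p]}$. After $\mu-1$ differentiations, we reach a polynomial of order $1$ in $B/\nfr^{[p]}$. It has order $1$ in $B$, because $\nfr^{[p]}\subset\nfr^2$.
\end{proof}

\subsection{The product of the partial degrees}

\begin{theorem}\label{thm-product}
In any characteristic, one has $d\le\delta_1\cdots\delta_c\ll d$.
\end{theorem}

\begin{proof}
Only the second inequality needs a proof. Assume first that $k$ has positive characteristic, and put $e_j=\deg Y_j$. Call $j\in\{0,\dots,c-1\}$ a gap if $\delta_{j+1}>8NC_1\delta_j$. Let $j<j'$ be consecutive elements of the set formed by $0$, $c$ and the gaps. It suffices to show that
\begin{equation}\label{eq-block}
e_j\,\delta_{j+1}\cdots\delta_{j'}\ll e_{j'}.
\end{equation}
Note that $\delta_{j'}\ll\delta_{j+1}$. If $j$ is not a gap, then $j=0$ and the left-hand side of \eqref{eq-block} is bounded.

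Suppose that $j$ is a gap, and put $t=\lfloor\delta_{j+1}/(2C_1)\rfloor$. Then $t\ge4N\delta_j$ and $C_1(t+\delta_j)<\delta_{j+1}$. By Proposition~\ref{prop-root}, the ideals $\pfr_j\subset\pfr_{j'}\subset\pfr$ agree in degrees at most $t$. Lemma~\ref{lem-hilbert} now gives
\[
e_jt^{N-j}\ll h_{Y_j}(t)=h_{Y_{j'}}(t)\ll e_{j'}t^{N-j'},
\]
which proves \eqref{eq-block}.

If $k$ has characteristic $0$, spread $X$ out over a finitely generated subring of $k$. After shrinking the base, the geometric fibers are varieties of codimension $c$ and degree $d$. We may also assume that for each $t\le\delta_c$, the space of equations of degree at most $t$ commutes with base change, and that its Jacobian matrix has the same generic rank on all fibers. All geometric fibers then have the same partial degrees. We conclude by taking a fiber of positive characteristic.
\end{proof}

\section{Chern classes of the normal bundle}\label{sec-chern}

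From now on, $X$ is smooth.

\subsection{The flag defined by a system of equations}\label{subsec-flag}
Let $f_1,\dots,f_r$ be forms of degrees $t_1\le\dots\le t_r$ that vanish on $X$ and have generically independent differentials along $X$. Each $df_i$ is a section of $E^\vee(t_i-1)$. Over a dense open subset of $X$, these sections define a flag in $E^\vee$. Let $\rho\colon X'\to X$ be the closure of the corresponding section of the flag bundle. We obtain subbundles
\[
0=\Fcal_0\subset\Fcal_1\subset\dots\subset\Fcal_r\subset\rho^*E^\vee,\qquad\operatorname{rank}\Fcal_i=i.
\]
Put $G_i=c_1(\Fcal_i^\vee)$ and $\Qcal_i=\Fcal_i^\vee(1)$. Thus $\Qcal_i$ is a quotient of $\rho^*\Ncal$, with Chern roots $G_l-G_{l-1}+H$ for $1\le l\le i$.

\begin{lemma}\label{lem-G}
The class $G_i$ is nef, and $G_i\le c\,t_iH$.
\end{lemma}

\begin{proof}
The bundle $\Fcal_i^\vee$ is a quotient of $\rho^*E$, so $G_i$ is nef. The product $df_1\wedge\dots\wedge df_i$ is a nonzero section of $(\det\Fcal_i)(t_1+\dots+t_i-i)$.
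\end{proof}

\subsection{The Halphen bound}

\begin{theorem}\label{thm-halphen}
For $0\le j\le\min(c,n)$, one has
\[
m_j\le c_j(\Ncal)H^{n-j}\ll d\,\delta_{c-j+1}\cdots\delta_c\ll\frac{d^2}{\delta_1\cdots\delta_{c-j}}.
\]
\end{theorem}

\begin{proof}
The first inequality follows from
\begin{equation}\label{eq-twist}
c_j(\Ncal)H^{n-j}=\sum_{i=0}^j\binom{c-i}{j-i}m_i.
\end{equation}
Apply Section~\ref{subsec-flag} to the equations $f_1,\dots,f_c$ of Section~\ref{sec-degrees}. Then
\[
\rho^*c_j(\Ncal)=\sum_{i_1<\dots<i_j}\ \prod_{l=1}^j\,(G_{i_l}-G_{i_l-1}+H).
\]
The three classes in the $l$th factor are nef and at most $c\,\delta_{i_l}H$. Expand the product and intersect with $H^{n-j}$. By monotonicity, each term has absolute value at most $c^j\delta_{i_1}\cdots\delta_{i_j}d$. This proves the second inequality. The third one is Theorem~\ref{thm-product}.
\end{proof}

\subsection{The opposite inequality}

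\begin{theorem}\label{thm-twosided}
If $N\le2n$, then for $0\le j\le c$,
\[
\frac{d^2}{\delta_1\cdots\delta_{c-j}}\le d\,\delta_{c-j+1}\cdots\delta_c\ll c_j(\Ncal)H^{n-j}.
\]
\end{theorem}

\begin{proof}
The first inequality is B\'ezout's. Put $\mu_j=m_j/(d\,\delta_{c-j+1}\cdots\delta_c)$, so that $\mu_0=1$ and $\mu_j\ll1$. Let $0\le r<c$ and $j=c-r$. If $\Ncal'$ is the kernel of $\rho^*\Ncal\to\Qcal_r$, then \eqref{eq-self} gives $d^2=c_r(\Qcal_r)c_j(\Ncal')H^{n-c}$. The class $c_j(\Ncal')$ is a universal linear combination of products of $c_{j-i}(E)$ with monomials of degree $i$ in $H,G_1,\dots,G_r$. By monotonicity,
\[
d^2\ll\delta_1\cdots\delta_r\sum_{i=0}^j\delta_r^i\,m_{j-i}.
\]
Using Theorems~\ref{thm-product} and~\ref{thm-halphen}, we get $1\ll\mu_{c-r}+\delta_r/\delta_{r+1}$. Hence there is a constant $C_2$, depending only on $N$, such that $1\ll\mu_{c-r}$ for all $r$ in the set
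\[
\Sigma=\{c\}\cup\{r\mid0\le r<c,\ \delta_{r+1}\ge C_2\delta_r\}.
\]

If $r<r'$ are consecutive in $\Sigma$, the numbers $\delta_{r+1},\dots,\delta_{r'}$ are comparable. The log-concavity in \eqref{eq-logconcave} then gives $1\ll\mu_j$ for $c-r'\le j\le c-r$. This proves the theorem for $j\le c-r_0$, where $r_0=\min\Sigma$. Finally, $\delta_1,\dots,\delta_{r_0}$ are bounded, and $c_j(\Ncal)H^{n-j}\ge m_{c-r_0}$ for $j\ge c-r_0$ by \eqref{eq-twist}. This gives the remaining cases.
\end{proof}

\section{Bigness of the canonical class}\label{sec-main}

\subsection{The range $N\le2n-2$}
Over $\CC$, the following lemma is a consequence of Barth's theorem.

\begin{lemma}\label{lem-barth}
If $c\le n-2$, then $A$ is numerically equivalent to $\lambda H$.
\end{lemma}

\begin{proof}
Let $\iota\colon X\to\PP^N$ be the inclusion. By the self-intersection formula,
\[
a_1H^{c+1}=\iota^*\iota_*A=c_c(\Ncal)A=dH^cA.
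\]
Multiplying by $AH^{n-c-2}$ gives $a_1^2=da_2$. Thus $D=A-\lambda H$ satisfies $DH^{n-1}=D^2H^{n-2}=0$. Such a class is numerically trivial by \cite[Expos\'e~XIII, Th\'eor\`eme~4.6]{SGA6}.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm-main}
There are constants $s_0,\varepsilon>0$, depending only on $N$, such that $K_X-\varepsilon s(X)H$ is big whenever $N\le2n$ and $s(X)>s_0$.
\end{theorem}

\begin{proof}
Put $s=s(X)=\delta_1$, and assume that $s$ is large in terms of $N$. Since $K_X=A-(n+1)H$, it suffices to find $t$ with $s\ll t$ such that $A-tH$ is big. Theorem~\ref{thm-halphen} gives
\begin{equation}\label{eq-small}
m_{c-i}\ll d^2/s^i,\qquad0\le i\le c.
\end{equation}
By \eqref{eq-self}, we may therefore assume that $m_c\ge d^2/2$. By \eqref{eq-logconcave}, we have $m_c\le(n\lambda)^cd$. Also $s^c\ll d$ by Theorem~\ref{thm-product}. Hence
\begin{equation}\label{eq-slambda}
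s\ll\lambda.
\end{equation}
If $c\le n-2$, we conclude by Lemma~\ref{lem-barth}. In the two other cases, we work on the variety $Z$ of Lemma~\ref{lem-M}. A class on $X$ is big if its pullback to $Z$ is big.

\emph{The case $c=n$.} We have $M^n=m_n\ge d^2/2$ and $M^{n-1}H=m_{n-1}\ll d^2/s$. By Siu's criterion, $M-tH$ is big for some $t$ with $s\ll t$. Since $M\le A$, the class $A-tH$ is big.

\emph{The case $c=n-1$.} Put $\eta=s/\lambda$, and consider the nef $\QQ$-divisor $D=M+\eta A$. By \eqref{eq-Alambda}, we have $\eta A\le nsH$. So \eqref{eq-small} gives
\[
D^{n-1}H\le(M+nsH)^cH=\sum_{i=0}^c\binom ci(ns)^im_{c-i}\ll d^2.
\]
Next, intersect the identity of cycles in \eqref{eq-self} with $A$. Using \eqref{eq-Alambda} and \eqref{eq-small}, we find for large $s$ that
\[
M^cA=\lambda d^2-\sum_{j<c}M^jH^{c-j}A\ \ge\ \lambda d^2-n\lambda\sum_{j<c}m_j\ \ge\ \frac{\lambda d^2}{2}.
\]
Therefore $D^n\ge\eta M^cA\ge sd^2/2$. By Siu's criterion, $D-t'H$ is big for some $t'$ with $s\ll t'$. Finally $D\le(1+\eta)A$, and $\eta\ll1$ by \eqref{eq-slambda}. We may take $t=t'/(1+\eta)$.
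\end{proof}

\section{Divisors in a variety of bounded degree}\label{sec-divisor}

In Sections~\ref{subsec-genus}--\ref{subsec-volume}, we assume that $n\ge2$, that $c\le n$, and that $X$ lies on a variety $Y$ of dimension $n+1$ and degree $e$. Implied constants may depend on $N$ and $e$, and $d$ is large in terms of these two numbers.

\subsection{The sectional genus}\label{subsec-genus}

\begin{proposition}\label{prop-a1}
One has $a_1\ge d^2/e-O(d)$.
\end{proposition}

\begin{proof}
If $c=1$, then $e=1$ and $a_1=d(d-1)$. Assume that $c\ge2$. By Theorem~\ref{thm-product} applied to $Y$, there are forms $f_1,\dots,f_{c-1}$ of degree $O(1)$ that vanish on $Y$ and have a maximal Jacobian minor that is nonzero on $Y$. The zero locus of this minor on $Y$ has degree $O(1)$, so it does not contain $X$. Hence $Y$ is smooth, and defined by the $f_i$, near a general point of $X$.

Apply Section~\ref{subsec-flag} to these forms, and put $\Qcal=\Qcal_{c-1}$. The kernel of $\rho^*\Ncal\to\Qcal$ is a line bundle of class $A+H-G_{c-1}$. By Lemma~\ref{lem-G}, every monomial of degree $n$ in $H,G_1,\dots,G_{c-1}$ is $O(d)$. Therefore
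\begin{equation}\label{eq-dsquare}
d^2=c_c(\Ncal)H^{n-c}=c_{c-1}(\Qcal)\,A\,H^{n-c}+O(d).
\end{equation}

We now compute the refined intersection product of $X$ and $Y$ in $\PP^N$. It is a cycle class on $X\cap Y=X$, equal to $eH^{c-1}$. By definition, it is also the intersection of the zero section of $T_{\PP^N}|_X$ with the normal cone of the diagonal $X\subset X\times Y$; see \cite[Sections~6.1 and~8.1]{Ful}.

Over a dense open subset of $X$, this cone is $T_Y|_X$. So it has exactly one component dominating $X$, with multiplicity one. That component is the birational image of the subbundle $\ker(\rho^*T_{\PP^N}\to\Qcal)$, and it contributes $\rho_*c_{c-1}(\Qcal)$. The other components contribute nonnegative cycles, because $T_{\PP^N}$ is globally generated \cite[Theorem~12.1(a)]{Ful}. Since $A$ and $H$ are nef, we get $c_{c-1}(\Qcal)AH^{n-c}\le ea_1$. We conclude by \eqref{eq-dsquare}.
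\end{proof}

\subsection{The surface section}
As in \cite{EP}, a nearly maximal sectional genus forces a large Euler characteristic. We need the exact leading term.

\begin{proposition}\label{prop-a2}
One has $a_1=d^2/e+O(d)$ and $a_2=d^3/e^2+O(d^2)$.
\end{proposition}

\begin{proof}
Let $\Gamma\subset C\subset S$ be general linear sections of $X$ of dimensions $0$, $1$ and $2$. The $d$ points of $\Gamma$ lie on an integral curve $Y'$ of degree $e$, the corresponding section of $Y$.

Any $e$ points impose at least $\min(j+1,e)$ conditions on forms of degree $j$. So $h_{Y'}(j)\ge ej-O(1)$ by \eqref{eq-difference}. By passing to the normalization, we see that the sections of $\Ocal_{Y'}(j)$ vanishing on $\Gamma$ form a space of dimension at most $\max(0,ej-d+1)$. Hence
\[
h_\Gamma(j)\ge\min(ej,d)-O(1),\qquad j\ge0.
\]
Using \eqref{eq-difference} again, we obtain
\begin{align}
h_C(d)&\ge\sum_{j=0}^dh_\Gamma(j)\ge d^2-\frac{d^2}{2e}-O(d),\label{eq-hC}\\
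h_S(d)&\ge\sum_{j=0}^d(d-j+1)h_\Gamma(j)\ge\frac{d^3}2-\frac{d^3}{2e}+\frac{d^3}{6e^2}-O(d^2).\label{eq-hS}
\end{align}

The ideal sheaf of an integral curve of degree $d$ is $d$-regular, in any characteristic \cite{GLP}. Thus $h_C(t)=\chi(\Ocal_C(t))$ for $t\ge d$. Since $\deg K_C=a_1-2d$, we have $h_C(d)=d^2+d-a_1/2$. So \eqref{eq-hC} gives $a_1\le d^2/e+O(d)$. With Proposition~\ref{prop-a1}, this proves the first estimate.

For $t\ge d$, we have
\[
\chi(\Ocal_S(t))-\chi(\Ocal_S(t-1))=h_C(t)\le h_S(t)-h_S(t-1).
\]
Hence $\chi(\Ocal_S(t))-h_S(t)$ is nonincreasing for $t\ge d$. It vanishes for large $t$, so $\chi(\Ocal_S(d))\ge h_S(d)$. Since $K_S=(A-3H)|_S$, the Riemann--Roch theorem gives
\[
\chi(\Ocal_S(d))=\frac{d^3}2-\frac{d^3}{2e}+\chi(\Ocal_S)+O(d^2).
\]
Comparing with \eqref{eq-hS}, we find $\chi(\Ocal_S)\ge d^3/(6e^2)-O(d^2)$.

By \eqref{eq-self}, we have $m_2\le d^2$. The normal bundle sequence of $S\subset\PP^{c+2}$ shows that $K_S^2$ and $c_2(T_S)$ are both $a_2+O(d^2)$. Noether's formula then gives $6\chi(\Ocal_S)=a_2+O(d^2)$. Thus $a_2\ge d^3/e^2-O(d^2)$. The opposite inequality follows from $da_2\le a_1^2$.
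\end{proof}

\subsection{The volume}\label{subsec-volume}

\begin{theorem}\label{thm-divisor}
Assume that $N\le2n$ and that $X$ lies on a variety of dimension $n+1$ and degree $e$. If $d$ is large in terms of $N$ and $e$, then $X$ is of general type.
\end{theorem}

\begin{proof}
The case of plane curves is clear, so let $n\ge2$. Suppose that there is a sequence of counterexamples, possibly over different fields, with $n,N,e$ fixed and $d\to\infty$.

A smooth variety of degree $d$ is cut out scheme-theoretically by forms of degree $d$, namely cones over its linear projections \cite{Mum}. So $\Ncal^\vee(d)$ is globally generated, and $cdH-A$ is nef. Put
\[
b=ce,\qquad\Delta=\frac edA-H.
\]
The classes $H+\Delta$ and $(b-1)H-\Delta$ are nef. Hence $H\pm\Delta/b$ are nef, and the numbers $\Delta^jH^{n-j}/d$ are bounded by monotonicity. After passing to a subsequence, they converge to limits $w_j$. We have $w_0=1$, and $w_1=w_2=0$ by Proposition~\ref{prop-a2}.

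We claim that $w_j=0$ for all $1\le j\le n$. Assume that $w_1=\dots=w_j=0$ for some $2\le j<n$, and put
\[
\Omega_\pm=(H+\Delta/b)^{j-2}(H\pm\Delta/b)H^{n-j-1}.
\]
The Hodge index inequality for the nef classes $H$ and $H+\Delta$ is equivalent to
\[
(\Omega_\pm H^2)(\Omega_\pm\Delta^2)\le(\Omega_\pm H\Delta)^2.
\]
After division by $d$, the three intersection numbers tend to $1$, $\pm w_{j+1}/b^{j-1}$ and $0$, respectively. Both signs occur, so $w_{j+1}=0$. This proves the claim.

It follows that $a_j\sim d\,(d/e)^j$ for all $j$. In particular, $a_n/a_{n-1}\to\infty$. By Siu's criterion, $K_X=A-(n+1)H$ is eventually big, a contradiction.
\end{proof}

\subsection{Applications to boundedness}

\begin{corollary}\label{cor-codim2}
For each $n\ge2$, the smooth $n$-folds in $\PP^{n+2}_k$ that are not of general type have bounded degree. The bound does not depend on $k$.
\end{corollary}

\begin{proof}
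By Theorem~\ref{thm-main}, such a variety lies on an integral hypersurface of degree at most $s_0$. This hypersurface has dimension $n+1$, so Theorem~\ref{thm-divisor} applies.
\end{proof}

\begin{corollary}\label{cor-sections}
Assume that $n\ge2$ and $N\le2n$. If $d$ is large in terms of $N$, then every smooth surface cut on $X$ by a linear subspace of codimension $n-2$ is of general type.
\end{corollary}

\begin{proof}
The canonical class of such a surface is the restriction of $A-3H$. By Siu's criterion, it is big if $a_2>6a_1$. Suppose that $a_2\le 6a_1$ along a sequence with $n,N$ fixed and $d\to\infty$. We may assume that $\delta_{c-1}$ is either bounded or tends to infinity.

In the first case, $X$ lies on the $(n+1)$-fold $Y_{c-1}$, which has bounded degree. Then $a_2/a_1\to\infty$ by Proposition~\ref{prop-a2}.

In the second case, $c\ge2$ and $m_1=o(d^2)$ by Theorem~\ref{thm-halphen}. By \eqref{eq-self}, we may assume that $m_j\ge d^2/(c+1)$ for some fixed $j$ with $2\le j\le c$. By \eqref{eq-logconcave},
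\[
(a_2/a_1)^{j-1}\ge(m_2/m_1)^{j-1}\ge m_j/m_1\longrightarrow\infty.
\]
Both cases give a contradiction.
\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Complete intersections}
Let $X$ be a smooth complete intersection of $c$ hypersurfaces of degree $s$. Then $s(X)=s$ and $K_X=(cs-N-1)H$. So the linear growth in $s(X)$ in Theorem~\ref{thm-main} cannot be improved.

\subsection{The case $N=2n+1$}
Fix $s\ge1$, and choose a finite subset of $\PP^{2n+1}$ that lies on no hypersurface of degree $s$. For large $m$, some $(2n+2)$-tuple of forms of degree $m$ on $\PP^n$ has image containing this subset. Hence a general tuple satisfies no relation of degree $s$. A general tuple also defines an embedding. We obtain smooth rational $n$-folds $X\subset\PP^{2n+1}$ with $s(X)>s$. Thus Theorem~\ref{thm-main} fails for $N=2n+1$.

Now let $n\ge2$, and let $V\subset\PP^n$ be a smooth hypersurface of large degree. The $n$-fold $\PP^1\times V$ is not of general type. It has large degree, and it lies on the Segre variety $\PP^1\times\PP^n\subset\PP^{2n+1}$, which has dimension and degree $n+1$. Thus Theorem~\ref{thm-divisor} also fails for $N=2n+1$.

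\end{document}
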